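\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\opt}{\mathsf{OPT}}
\newcommand{\wait}{\mathsf{wait}}
\newcommand{\capc}{\mathsf{cap}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\poly}{\mathrm{poly}}

\title{Efficient Policies are Almost Optimal in Stochastic Scheduling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The operator of a cluster of identical machines has to run jobs whose sizes are known only in distribution. The best course of action reacts to everything observed so far, and it is the solution of an exponentially large dynamic program. The operator can instead settle for a policy that is computed in polynomial time. How much is lost by doing so?

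In precise terms, $n$ jobs with weights, release dates and independent random sizes are scheduled without preemption on $m$ machines, and the goal is to minimize the expected total weighted completion time. The classical approximation ratios for this problem are constants that grow with $\Delta$, an upper bound on the squared coefficients of variation of the sizes. Our main result is an efficient polynomial-time approximation scheme: in time $f(\eps,\Delta)$ times a polynomial in the input size, we compute a policy that is within a factor $1+\eps$ of the optimal adaptive policy. To our knowledge, no approximation scheme was known even for exponentially distributed jobs without release dates, where the best ratio was $4/3$.

We derive this result from an additive approximation scheme that holds for arbitrary distributions. As further consequences we obtain approximation schemes for heavy-tailed sizes that reach a constant fraction of their mean with constant probability, and for a single machine with release dates and no assumption on the distributions.
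\end{abstract}

\section{Introduction}

Optimal policies for stochastic scheduling rarely have a simple form. For total weighted completion time without release dates, a priority rule is optimal on a single machine \cite{R66}, and on parallel machines when the jobs are exponential and have equal weights \cite{WP80}. Beyond such cases, a long line of work that starts with M\"ohring, Schulz and Uetz \cite{MSU99} develops approximation algorithms. Their guarantees depend on an upper bound $\Delta$ on the squared coefficients of variation of the job sizes. Without release dates the best known ratio is $1+\frac12(\sqrt2-1)(1+\Delta)$, and it is $4/3$ for exponential jobs \cite{JS18}. Both bounds are for the rule that sorts the jobs by weight over expected size, and this rule can lose a factor of $1.243$ on exponential jobs \cite{JSU13}. With release dates the ratio is $2+\Delta$ \cite{S08,SSU16}.

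Deterministic jobs are understood much better. Polynomial-time approximation schemes have been known for over twenty-five years, both without release dates \cite{SW00} and with them \cite{ABC99}. We ask whether the same is possible for random jobs. The difficulty is that the competitor is now an adaptive policy, which may change its plans whenever a job turns out to be longer or shorter than expected.

The model is the standard one. There are $m$ identical machines and $n$ jobs. Job $j$ has a weight $w_j>0$, a release date $r_j\ge0$, and a random size $X_j\geq 0$ with mean $0<\mu_j<\infty$. The sizes are independent and their distributions are known. A \emph{policy} chooses for every job a machine and a start time $S_j\ge r_j$, and the job then holds that machine during $[S_j,S_j+X_j)$. The policy may leave machines idle and may toss coins. Its decisions depend only on the past, so it learns the size of a job only by watching it run.\footnote{Several jobs may be started at the same instant, one after the other, and a job of size zero completes at once. The start time of job $j$ and its position in the order of starts are independent of $X_j$.} The \emph{cost} of a policy is $\E\sum_j w_j(S_j+X_j)$, and $\opt$ is the infimum of the cost over all policies. Our main result answers the question positively:

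\vspace{0.1in}\noindent\textbf{Theorem: }Suppose that $\Var[X_j]\le\Delta\mu_j^2$ for all $j$. For every $\eps>0$, a policy of cost at most $(1+\eps)\opt$ can be computed in time $f(\eps,\Delta)$ times a polynomial in the input size.

\vspace{0.1in}\noindent The number of machines is part of the input, and the degree of the polynomial is an absolute constant. A fully polynomial scheme would imply $\mathrm P=\mathrm{NP}$, since the deterministic problem is strongly NP-hard \cite{LRB77}.

The variance plays a small role in the proof. Let $\mathsf{DET}$ be the optimal cost of the deterministic instance in which job $j$ has size $\mu_j$. What we really prove is a guarantee for all distributions:

\vspace{0.1in}\noindent\textbf{Theorem: }For every $\eps>0$ and arbitrary distributions, a policy of cost at most $\opt+\eps\cdot\mathsf{DET}$ can be computed in time $f(\eps)$ times a polynomial in the input size.

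\vspace{0.1in}\noindent This is an approximation scheme on every class of instances with $\mathsf{DET}=O(\opt)$. Bounded $\Delta$ is one such class. Another consists of the instances with $\Pr[X_j\ge c\mu_j]\ge c$ for a constant $c>0$, where the variances may be infinite. A third consists of all single-machine instances with release dates, for which, as far as we know, only constant factors were available (e.g., $3$ in \cite{MSU99}).

The problem becomes easier as the number of machines grows, and for large $m$ no dependence on $\eps$ is needed in the running time:

\vspace{0.1in}\noindent\textbf{Theorem: }For $m\geq 2$ and arbitrary distributions, a policy of cost at most $\opt+O\big(\sqrt{\log m/m}\big)\cdot\mathsf{DET}$ can be computed in polynomial time.

\vspace{0.1in}\noindent Our approach comes from auction theory. Ban, Cohen, Dobzinski and Ashlagi \cite{BCDA21} show that bidders drawn from a constant number of distributions suffice for nearly the best possible revenue of a second-price auction. They cut each distribution into low, middle and high values, sort the distributions into constantly many groups by the rounded probabilities of their middle values, and account for the rare high values one pair at a time. They also make room for corrections by removing a random $\eps$-fraction of the bidders. Each of these steps has a counterpart here. Low sizes will matter only through their means. Jobs with similar middle sizes will be interchangeable. A high size blocks one machine, so when $m\geq2$ it delays the other jobs substantially only together with a second high size. The new difficulty is that an auction is a fixed function of the values, whereas a policy reacts to them. Exchanging two similar jobs changes what the policy sees, when it sees it, and on which machine. Most of our work goes into a simulation that controls these changes.

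Several other ingredients are also borrowed. Describing a set of small items by a rounded signature, and replacing an adaptive policy by one that commits to a block of items at a time, are ideas from the stochastic knapsack literature \cite{BGK11,LY13}. There the items are processed one at a time and each size is revealed immediately. The time-indexed relaxation that we use for many machines is a variant of the one in \cite{SSU16}, and scaling such a relaxation down before sampling from it is common in the allocation of reusable resources (e.g., \cite{FNS22}). The separation of time scales is in the spirit of \cite{SW00,ABC99}.

The approximation schemes closest to ours are for Bernoulli jobs, which have one nonzero size each, with unit weights and no release dates. Antoniadis et al.\ \cite{AHSU25} give a polynomial-time scheme when the number of distinct sizes is constant, and Hwang \cite{H26} gives a quasi-polynomial scheme for any sizes. These results allow unbounded $\Delta$ and are incomparable to ours. Earlier work on unbounded $\Delta$ gives ratios that grow with $m$ or $n$ \cite{IMP15,GMZ23}. Moseley et al.\ \cite{MPUZ26} prove that the exact problem is \#P-hard.

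We end with the computational model and the limits of our results. The numbers $w_j,r_j,\mu_j$ are rational, and the algorithm accesses the distribution of $X_j$ by evaluating $\Pr[X_j\le t]$ and $\E[X_j\one\{X_j\le t\}]$ at rational points $t$. For explicitly listed finite distributions all running times are in the usual bit model. For other distributions, such as the exponential, we treat the answers as exact numbers with unit-cost arithmetic. The computed policy may be randomized, and it makes each decision within the same time bound. We have not tried to optimize $f$, which is a tower of exponentials of fixed height. Finally, for $m\ge2$ and arbitrary distributions $\mathsf{DET}$ can be much larger than $\opt$ (Appendix~\ref{app:gap}), and we do not obtain a constant approximation ratio in that generality.

\section{From Additive to Multiplicative Guarantees}\label{sec:main}

We start with the full statement of the main result. Below, $|I|$ is the input size.

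\begin{theorem}\label{thm:main}
For every $\eps>0$, a policy of cost at most $(1+\eps)\opt$ can be computed
\begin{enumerate}
\item[(a)] in time $f(\eps,\Delta)\cdot\poly(|I|)$, if $\Var[X_j]\le\Delta\mu_j^2$ for all $j$;
\item[(b)] in time $f(\eps,c)\cdot\poly(|I|)$, if $\Pr[X_j\ge c\mu_j]\ge c$ for all $j$, where $0<c\le1$;
\item[(c)] in time $f(\eps)\cdot\poly(|I|)$, if $m=1$.
\end{enumerate}
\end{theorem}

Number the jobs so that $w_1/\mu_1\ge\dots\ge w_n/\mu_n$. Define the \emph{time scale} of job $j$ and the \emph{benchmark} by
\[
T_j=r_j+\mu_j+\frac1m\sum_{i\le j}\mu_i,\qquad\qquad Z=\sum_j w_jT_j .
\]
Sections~\ref{sec:many} and~\ref{sec:few} prove the following theorem.

\begin{theorem}\label{thm:add}
For every $\eps>0$ and arbitrary distributions, a policy of cost at most $\opt+\eps Z$ can be computed in time $f(\eps)\cdot\poly(|I|)$.
\end{theorem}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:add} and the next lemma. Its case (a) is essentially the lower bound of \cite{MSU99}. Applied to the deterministic instance with sizes $\mu_j$, it also gives $Z\le2\cdot\mathsf{DET}$, and hence the additive statements in the introduction.

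\begin{lemma}\label{lem:lb}
In cases (a), (b) and (c) of Theorem~\ref{thm:main}, the ratio $Z/\opt$ is at most $2+\Delta/2$, $1+1/c^2$ and $2$, respectively.
\end{lemma}
\begin{proof}
Fix a policy and a set $A$ of jobs. Let $Y_j\in[0,X_j]$ be a function of $X_j$. On each machine, $S_j$ is at least the sum of $Y_i$ over the earlier jobs of $A$ on that machine. Summing over the machines and using the Cauchy--Schwarz inequality,
\[
\sum_{j\in A}Y_jS_j\ \ge\ \frac1{2m}\Big(\sum_{j\in A}Y_j\Big)^2-\frac12\sum_{j\in A}Y_j^2 .
\]
In cases (a) and (c) take $Y_j=X_j$. In case (b) take $Y_j$ to be the multiple of $\one\{X_j\ge c\mu_j\}$ with mean $c^2\mu_j$. Then $Y_j\le c\mu_j$, so $\E Y_j^2\le c^3\mu_j^2$. Since $Y_j$ is independent of $S_j$, taking expectations gives
\[
\sum_{j\in A}\mu_j\E S_j\ \ge\ \frac{\alpha}{2m}\Big(\sum_{j\in A}\mu_j\Big)^2-\frac\zeta2\sum_{j\in A}\mu_j^2 ,
\]
where $(\alpha,\zeta)$ is $(1,1+\Delta)$, $(c^2,c)$ and $(1,1)$ in the three cases. In case (c) the variances cancel because $m=1$, and so they do when one first truncates the $Y_j$ and passes to the limit, which covers infinite variances.

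Multiply the inequality for $A=\{1,\dots,k\}$ by $w_k/\mu_k-w_{k+1}/\mu_{k+1}\ge0$, where the last ratio is $0$ for $k=n$, and sum over $k$. This gives
\[
\sum_j w_j\E S_j\ \ge\ \frac\alpha m\sum_jw_j\Big(\sum_{i\le j}\mu_i-\frac{\mu_j}2\Big)-\frac\zeta2\sum_jw_j\mu_j .
\]
Hence $\frac1m\sum_jw_j\sum_{i\le j}\mu_i$ is at most $\max\{\frac1\alpha,\frac{\zeta+\alpha}{2\alpha}\}$ times the cost of the policy. This maximum is $1+\Delta/2$, $1/c^2$ and $1$, respectively. The rest of the benchmark, $\sum_jw_j(r_j+\mu_j)$, is at most $\opt$.
\end{proof}

The term $\sum_jw_j\mu_j$ of the cost is the same for all policies. From now on we therefore work with the \emph{waiting cost} $\wait(\pi)=\sum_jw_j\E S_j$ of a policy $\pi$, and write $\wait^*$ for its infimum. We will use two simple facts about time scales.

\begin{claim}\label{clm:list}
\begin{enumerate}
\item[(i)] For every $t\geq 0$, $\sum_{i:T_i\le t}\mu_i\le mt$.
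\item[(ii)] Let $s\ge1$. Start the jobs of a set $Q$ on $k$ machines in nondecreasing order of $T_j$, each as early as possible but not before $sT_j$. Then $S_j\le sT_j+\frac1k\sum_iX_i$, where the sum is over the jobs $i\in Q$ that precede $j$.
\end{enumerate}
In particular, $\wait^*\le2Z$.
\end{claim}
\begin{proof}
For (i), let $j$ be the largest index with $T_j\le t$. The sum is at most $\sum_{i\le j}\mu_i\le mT_j$. For (ii), throughout $[sT_j,S_j)$ all $k$ machines run jobs that precede $j$. Taking $s=1$, $k=m$ and all the jobs gives $\E S_j\le2T_j$.
\end{proof}

\section{Almost Optimal Policies with Many Machines}\label{sec:many}

When there are many machines, the number of busy ones is predictable, and a linear program captures the optimal policy.

\begin{theorem}\label{thm:many}
Let $0<\theta\le\frac1{10}$ be rational and let $m\ge9\theta^{-2}\ln(1/\theta)$. A policy with waiting cost at most $\wait^*+50\theta Z$ can be computed in time $\poly(|I|,1/\theta)$.
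\end{theorem}

Taking $\theta=\Theta(\sqrt{\log m/m})$ gives the third theorem of the introduction. For the finitely many $m$ that are too small for this choice, it follows from the policy in Claim~\ref{clm:list}.

\subsection{A Linear Program}

Let $t_0=\theta\min_jT_j$ and $\rho=\frac{\theta}{2(n+1)}$. A \emph{slot} is a time of the form $t_0(1+\rho)^i$ for an integer $i\ge0$. Let $h_j=T_j/\theta^2$, and let $q_j(t)$ be $\Pr[X_j>t]$ rounded down to a multiple of $1/n$. The program has a variable $x_{j,t}\ge0$ for every slot $t\in[r_j,h_j)$, and a variable $y_j\ge0$:
\begin{align*}
\text{minimize}\quad&\sum_jw_j\Big(\sum_tt\,x_{j,t}+h_jy_j\Big)\\
\text{subject to}\quad&\sum_tx_{j,t}+y_j=1&&\text{for every job $j$,}\\
&\sum_j\sum_{s\le t}x_{j,s}\,q_j(t-s)\le m&&\text{for every slot $t<\max_jh_j$.}
\end{align*}
Its size is polynomial in $|I|$ and $1/\theta$.

\begin{lemma}\label{lem:lp}
The value of the program is at most $(1+\theta)(\wait^*+\theta Z)$.
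\end{lemma}
\begin{proof}
Fix a policy. If $j$ is the $k$-th job that it starts, let $S'_j$ be the first slot that is at least $(S_j+t_0)(1+\rho)^k$. Then $S_j\le S'_j\le(1+\rho)^{k+1}(S_j+t_0)\le(1+\theta)(S_j+t_0)$. If $i$ is started before $j$, then its position is at most $k-1$, so
\[
S'_j-S'_i\ge(1+\rho)^k(S_j-S_i)\ge S_j-S_i .
\]
Thus the intervals $[S'_j,S'_j+X_j)$ of the jobs on one machine are still disjoint, and every time is covered by at most $m$ intervals. Set $x_{j,t}=\Pr[S'_j=t]$ and $y_j=\Pr[S'_j\ge h_j]$. Since $S'_j$ is independent of $X_j$, this solution is feasible. Its value is at most $\sum_jw_j\E S'_j$, and $t_0\sum_jw_j\le\theta Z$.
\end{proof}

\subsection{Rounding the Solution}

Let $(x,y)$ be an optimal solution. Set aside two \emph{side lanes} of $\lceil\theta m\rceil$ machines each. The other machines form the \emph{main lane}. Since $\theta m\ge1$, there are at least $(1-4\theta)m$ of them. The policy is as follows.
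\begin{enumerate}
\item Send each job to the first side lane with probability $6\theta$, independently.
\item Every other job $j$ independently draws slot $t$ with probability $x_{j,t}$, and no slot with probability $y_j$.
\item At its slot, a job starts in the main lane if that lane has a free machine. Otherwise it is \emph{rejected}. Rejected jobs and jobs with no slot go to the second side lane.
\item Run the side lanes as in Claim~\ref{clm:list}(ii), the first with $s=1$ and the second with $s=1/\theta^2$.
\end{enumerate}
The last step is well defined, because the lane of job $j$ is known before time $h_j$.

Suppose that job $j$ draws slot $t$. It is rejected only if at least $(1-4\theta)m$ other jobs $i$ drew a slot $t_i$ with $t_i\le t<t_i+X_i$. The number of such jobs is a sum of independent indicators. Its mean is at most $(1-6\theta)(m+1)\le(1-5\theta)m$, where the extra $1$ accounts for the rounding of $q_i$. By Bernstein's inequality, $j$ is rejected with probability at most $e^{-\theta^2m/3}\le\theta^3$.

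By Claim~\ref{clm:list}, a job in the first side lane has expected start time at most $T_j+6\theta\cdot mT_j/(\theta m)=7T_j$. For the second side lane, condition on all the coins and on the sizes of the jobs that run in the main lane. This determines the jobs of the second side lane and says nothing about their sizes. Hence such a job has expected start time at most $h_j+mT_j/(\theta m)=(1+\theta)h_j$. Altogether,
\[
\E S_j\le42\theta T_j+\sum_tt\,x_{j,t}+(y_j+\theta^3)(1+\theta)h_j\le(1+\theta)\Big(\sum_tt\,x_{j,t}+h_jy_j\Big)+44\theta T_j .
\]
By Lemma~\ref{lem:lp} and $\wait^*\le2Z$, the waiting cost is at most $(1+\theta)^2(\wait^*+\theta Z)+44\theta Z\le\wait^*+50\theta Z$. This proves Theorem~\ref{thm:many}.

\section{Almost Optimal Policies with Few Machines}\label{sec:few}

With few machines, a single long job can remove a large part of the capacity, and the policy has to react to it.

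\begin{theorem}\label{thm:few}
For every $m\geq1$ and $\eps>0$, a policy with waiting cost at most $\wait^*+\eps Z$ can be computed in time $f(\eps,m)\cdot\poly(|I|)$.
\end{theorem}

The plan is as follows. We first reduce to instances in which all jobs have comparable time scales. We then remove the high sizes, which leaves a problem with a bounded time horizon. Next we group the jobs by their low and middle sizes and pack each group into bundles. The number of bundles is constant, so a certain game played with them can be solved exactly. The main step is to show that the value of this game is close to the optimal cost. Throughout, $O(\cdot)$ hides only absolute constants.

\subsection{Separating the Time Scales}

A \emph{unit instance} is one with $\sum_j\mu_j\le1$, $\sum_jw_j\le1$, and $r_j\le1$ for all $j$. When all release dates are at most $1$, we call a policy \emph{prompt} if after time $1$ it never leaves all the machines idle while some job has not started. A prompt policy completes all jobs by time $1+\sum_jX_j$. Every policy can be made prompt without increasing its cost: nothing is observed while all machines are idle, so we can move the clock of the policy forward to its next start.

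\begin{lemma}\label{lem:bands}
Suppose that for every $\delta>0$ and every unit instance, a prompt policy with waiting cost at most $\wait^*+\delta$ can be computed in time $f(\delta,m)\cdot\poly(|I|)$. Then Theorem~\ref{thm:few} holds.
\end{lemma}
\begin{proof}
Let $q=\lceil6m/\eps\rceil$. For an offset $u\in\{0,\dots,q-1\}$ and $k\in\mathbb Z$, let $b_k=2^{u+kq}$. \emph{Band} $k$ consists of the jobs with $b_{k-1}<T_j\le b_k$. Let $k(j)$ be the band of job $j$. As $u$ varies, $b_{k(j)-1}$ runs over $q$ distinct powers of two smaller than $T_j$, whose sum is less than $2T_j$. So we can choose $u$ with $\sum_jw_jb_{k(j)-1}\le2Z/q$.

By Claim~\ref{clm:list}(i), band $k$ becomes a unit instance when we divide times by $mb_k$ and weights by the total weight $W_k$ of the band. Compute a prompt policy for it with $\delta=\eps/(m2^q)$. In the original units, its waiting cost exceeds the optimum of the band by at most $\eps b_{k-1}W_k$. These errors sum to at most $\eps Z$. The optima of the bands sum to at most $\wait^*$, because any policy for all the jobs can be run on a single band by simulating the other jobs.

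Run the nonempty bands in increasing order. Each band starts its own clock at $0$ when the earlier bands are complete, which respects the release dates. By promptness and Claim~\ref{clm:list}(i), the expected delay of band $k$ is at most $\sum_{k'<k}mb_{k'}+mb_{k-1}\le3mb_{k-1}$. The delays add at most $6mZ/q\le\eps Z$ to the cost. Rescaling $\eps$ finishes the proof.
\end{proof}

\subsection{Approximating the High Values}

Fix a unit instance and $0<\delta\le\frac12$, and let $H=2/\delta$. Sizes above $H$ are \emph{high}. On one machine a high size delays all the remaining jobs. Such sizes are rare, however, so only their contribution to the mean matters. The next lemma makes this precise and is proved in Appendix~\ref{app:missing}.

\begin{lemma}\label{lem:one}
Let $m=1$. Define $X'_j$ to equal $H$ with probability $\E[X_j\one\{X_j>H/2\}]/H$, and otherwise to have the law of $X_j$ conditioned on $X_j\le H/2$. A prompt policy for either of the instances $(X_j)$ and $(X'_j)$ can be efficiently converted into a prompt policy for the other, increasing the waiting cost by at most $12/H$.
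\end{lemma}

Note that $\sum_j\E X'_j\le2$. So, at a loss of $O(\delta)$, we may assume that
\begin{equation}\label{eq:assume}
\textstyle\sum_j\mu_j\le2,\qquad\text{and either $m\ge2$ or there are no high sizes.}
\end{equation}
We now impose the horizon $\Theta=H^2$. In the \emph{capped problem} a policy starts jobs only before time $\Theta$, may leave jobs unstarted, and pays $\E\sum_jw_j\min\{S_j,\Theta\}$. The optimal capped cost is at most $\wait^*$. Also $\wait^*\le3$, as we can run the jobs one after the other from time $1$.

\begin{lemma}\label{lem:cap}
Assume \eqref{eq:assume}. A policy whose capped cost is within $\delta$ of optimal extends to a policy with waiting cost at most $\wait^*+O(\delta)$.
\end{lemma}
\begin{proof}
Let $U$ be the set of jobs that are not started before time $\Theta$, and let $w(U)$ be their weight. From time $\Theta$ on, start a job of $U$ whenever a machine is free. The capped cost is at most $4$, so $\E\,w(U)\le4/\Theta$.

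Fix $j\in U$. At every moment of $[\Theta,S_j)$ all machines are busy. Suppose that some running job is not high. Then either it belongs to $U$, or it started before $\Theta$ and the moment is before $\Theta+H$. If all running jobs are high, then by \eqref{eq:assume} there are at least two of them. Therefore
\[
S_j-\Theta\le H+\sum_{i\in U}X_i+\sum_{i\ne i'}X_i\one\{X_{i'}>H\}.
\]
Given the history before $\Theta$, the first sum has mean at most $2$. By independence and Markov's inequality, the sum over pairs has mean at most $4/H$. So the waiting cost exceeds the capped cost by at most $\frac4\Theta(H+2)+\frac4H=O(\delta)$.
\end{proof}

Divide all times by $\Theta$. Nothing after time $1$ now affects the capped cost, so we may replace $X_j$ by $\min\{X_j,1\}$. In the rest of the section we thus consider
\[
X_j\in[0,1],\qquad r_j\in[0,1],\qquad\sum_j\mu_j\le1,\qquad\sum_jw_j\le1,\qquad\capc(\pi)=\E\sum_jw_j\min\{S_j,1\}.
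\]
Let $\capc^*$ be the infimum of $\capc(\pi)$. Fix $\beta\le\frac1{10}$ such that $1/\beta$ is an integer. We will compute a policy with $\capc(\pi)\le\capc^*+O(\beta)$. The cost of every run lies in $[0,1]$, so an event of probability $p$ affects the expected cost by at most $p$.

\subsection{Defining Low and Middle Values}

Let $\lambda_1=\beta/m$ and $\lambda_{i+1}=\lambda_i^9$. The intervals $(\lambda_i^8,\lambda_i/\beta]$ are disjoint. Hence some $\lambda\in\{\lambda_1,\dots,\lambda_{1/\beta}\}$ satisfies $\sum_j\E[X_j\one\{\lambda^8<X_j\le\lambda/\beta\}]\le\beta$. Fix such a $\lambda$, note that $m\lambda\le\beta$, and set
\[
\eta=\lambda^3,\qquad\xi=\lambda^4,\qquad L=\lambda^8,\qquad N=10/\eta .
\]
Sizes that are at most $L$ are \emph{low}, and sizes in $(\lambda,1]$ are \emph{middle}. A job is \emph{long} if it takes a middle size and \emph{short} otherwise. By the choice of $\lambda$ and Markov's inequality,
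\begin{equation}\label{eq:gap}
\sum_j\E\big[\min\{X_j,\lambda\}\one\{X_j>L\}\big]\le\beta+\lambda\sum_j\Pr[X_j>\lambda/\beta]\le2\beta .
\end{equation}
So the sizes between low and middle are negligible, and so is the time it takes to recognize the long jobs.

Let $G$ be the set of multiples of $\eta$ in $(\lambda,1]$. The \emph{rounded size} of a long job is its size rounded up to $G$. For $x\in G$ define
\[
p_{j,x}=\Pr[x-\eta<X_j\le x],\qquad\ell_j=\E[X_j\one\{X_j\le L\}],\qquad a_j=\mu_j+w_j .
\]
We call $a_j$ the \emph{mass} of job $j$. Observe that $\sum_ja_j\le2$, that $w_j,\ell_j\le a_j$, and that $\sum_xp_{j,x}\le a_j/\lambda$. For a set $B$ of jobs, $a(B)$, $w(B)$, $\ell(B)$ and $p_x(B)$ denote the corresponding sums.

We will twice use the following claim, whose proof is in Appendix~\ref{app:missing}.

\begin{claim}\label{clm:linear}
Let $R$ be a sequence of jobs with $a(R)\le\eta$. The \emph{linear law} of $R$ outputs $(j,x)$ with probability $p_{j,x}$, for $j\in R$ and $x\in G$, and outputs ``none'' otherwise. It can be coupled with the sizes of the jobs so that, with probability at least $1-\lambda^4$, either it outputs ``none'' and no job of $R$ is long, or it outputs $(j,x)$, job $j$ is the only long job of $R$, and its rounded size is $x$.
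\end{claim}

\subsection{Grouping the Jobs}

The \emph{signature} of job $j$ consists of $r_j$ rounded up to a multiple of $\eta$, together with the ratios
\[
w_j/a_j,\qquad\ell_j/a_j,\qquad p_{j,x}/a_j\quad(x\in G),
\]
each rounded down to a multiple of $\xi$. There are at most $\kappa=(1+\frac1{\lambda\xi})^{3+1/\eta}$ signatures. Let $\gamma=\lambda^2/(N\kappa)$.

Every job of mass more than $\gamma$ forms a \emph{group} by itself. The other jobs are divided into groups by signature. We cut each group into \emph{bundles}. A job of mass more than $\gamma$ is a bundle by itself. Every other group is cut greedily into bundles of mass at most $2\gamma$, all but the last of which have mass at least $\gamma$. There are at most $2/\gamma+\kappa$ bundles, a number that depends only on $\beta$ and $m$.

We now define a one-player game. It has a \emph{clock} that starts at $0$. Each bundle is either unused or used, and some used bundles are \emph{pending}. A pending bundle has an \emph{age}, which grows with the clock, and a hidden \emph{length} in $G$. Let $\varphi$ be $m$ minus the number of pending bundles. The player has two kinds of moves.
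\begin{description}
\item[Wait.] The clock advances by $L$.
\item[Launch.] This move is allowed at most $N$ times, and only if $\varphi\ge1$. The player chooses a nonempty union $B$ of unused bundles whose rounded release dates are at most the clock. Either $a(B)\le\eta$, or $B$ is a single job. These bundles become used, and their \emph{launch time} is the current clock. The clock then advances by $\ell(B)/\varphi$, rounded up to a multiple of $L$. Finally, at most one of these bundles becomes pending, with age $0$: the probability that it is bundle $b$ and has length $x$ is $p_x(b)$. The player sees $b$ but not $x$.
\end{description}
After every move, each pending bundle whose age is at least its length stops being pending, and its length is revealed. The player pays $\sum_bw(b)\min\{\text{launch time of }b,1\}$, where a bundle that is never launched has launch time $\infty$. Let $V$ be the optimal expected payment.

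Moves made after clock $1$ are irrelevant. A state consists of the clock, the number of launches, the unused bundles, and the pending bundles with their ages. Given the state, the hidden lengths are independent, and the length of $b$ is $x$ with probability proportional to $p_x(b)$, over the $x$ that exceed its age. Clocks and ages are multiples of $L$, and each move increases the clock or the number of launches. So the game is an acyclic Markov decision process with $f(\beta,m)$ states, and backward induction finds an optimal strategy. Randomization does not help the player.

\subsection{From the Game to a Policy}

\begin{lemma}\label{lem:upper}
An optimal strategy for the game yields a policy $\pi$ with $\capc(\pi)\le V+O(\beta)$.
\end{lemma}
\begin{proof}
The policy keeps a copy of the game and carries out the moves of the strategy until time $1$. Each pending bundle keeps one machine reserved for its long job. A wait takes time $L$.

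To launch $B$, start its jobs in a fixed order on the $\varphi$ unreserved machines, whenever one of them is free. If some job of $B$ is still running after time $\lambda$ of processing, it is long, and we \emph{abandon} the jobs of $B$ that have not yet started. The launch ends when all jobs of $B$ have been started or abandoned, each started one has completed or has been recognized as long, and at least as much time has passed as on the clock of the game. If exactly one long job was found, its bundle becomes pending, and its rounded size is the hidden length. If two were found, the policy gives up and starts no more jobs.

Every move takes at least as long in reality as in the game. Thus release dates are respected, and the long job of a pending bundle was started at least as long ago as the age of the bundle. So the policy can tell when the age reaches the length, and by then the machine is free.

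A launch of a single job has exactly the same outcome distribution as in the game. For the other launches apply Claim~\ref{clm:linear}. It follows that the copy can be coupled with a true play of the game so that they differ with probability at most $N\lambda^4=O(\beta)$. Jobs are abandoned only when $w(B)\le\eta$ and $B$ contains a long job. Hence the expected abandoned weight is at most $\eta\sum_j\Pr[X_j>\lambda]\le\eta/\lambda=O(\beta)$.

It remains to bound the delays. For a launch of $B$, let
\[
Y=\sum_{j\in B}X_j\one\{X_j\le L\},\qquad Y'=\sum_{j\in B}\min\{X_j,\lambda\}\one\{X_j>L\}.
\]
The work of the launch ends no later than list scheduling would with the sizes $\min\{X_j,\lambda\}$. These sizes sum to $Y+Y'$ and each is at most $L+Y'$, so this takes time at most $Y/\varphi+L+2Y'$. The real duration therefore exceeds the duration in the game by at most $|Y-\ell(B)|+L+2Y'$. The set $B$ is chosen before any of its sizes is seen. Given the past, $Y$ thus has mean $\ell(B)$ and variance at most $L\ell(B)\le L$. By \eqref{eq:gap}, the expected total excess over all launches is at most $N(\sqrt L+L)+4\beta=O(\beta)$.

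Finally, a launch lasts at most $\ell(B)+L\le2\eta$ in the game. So every launched job that is not abandoned starts by its launch time plus $2\eta$ plus the total excess, or else this sum is at least $1$. The lemma follows.
\end{proof}

\subsection{From a Policy to the Game}

\begin{lemma}\label{lem:lower}
$V\le\capc^*+O(\beta)$.
\end{lemma}

Fix a policy $\pi$ for the capped problem. By fixing its coins we may assume that it is deterministic. On histories that are inconsistent with the distributions, we let it start no further jobs. We describe a player that maintains an \emph{imaginary run} of $\pi$. The player draws the short sizes of this run privately, and takes the long jobs from the outcomes of the game.

\paragraph{The invariant.} Each long job of the imaginary run is \emph{tied} to a bundle that became pending in the game. The length $x$ of that bundle serves as the rounded size of the job. When $x$ is revealed, the player draws the exact size from the distribution of the job conditioned on $(x-\eta,x]$, or takes $x$ if this interval has probability zero.

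The player first waits until clock $2\eta$ and then works in phases, until the imaginary time is $1$. Let $t$ be the imaginary time at the beginning of a phase. The following will hold at that point:
\begin{enumerate}
\item[(I1)] the clock is at least $t+2\eta$;
\item[(I2)] the age of every pending bundle exceeds the imaginary running time so far of the job tied to it by at least $2\eta$.
\end{enumerate}
The size of a job that is tied to a pending bundle exceeds the age of that bundle minus $\eta$. By (I2), such a job runs beyond imaginary time $t+\eta$. The player knows the sizes of all other jobs started so far. So the player can continue the imaginary run up to time $t+\eta$ by choosing sizes for the new jobs, and at most $\varphi$ machines are available to these jobs.

\paragraph{A phase.} Each phase has three steps.
\begin{enumerate}
\item \emph{Draft.} Continue the imaginary run. Give each newly started job a fresh size, drawn conditioned on the job being short. Stop at time $\min\{t+\eta,1\}$, or just before a start that would bring the mass of the new jobs above $\eta$, whichever is first. Let $R$ be the sequence of new jobs and let $d\le\eta$ be the imaginary time that passed.

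There is one exception. If the first action of $\pi$ in the phase is to start, at time $t$, a job of mass more than $\eta$, then $R$ is this job alone and $d=0$. Its short size is drawn only if step 3 leaves it short. We call such a phase \emph{heavy} and the other phases \emph{light}.

\item \emph{Launch.} For each group $g$ let $A_g=a(R\cap g)$. Take unused bundles of $g$ one at a time, until none is left or the next would bring the mass taken above $A_g$. Let $A'_g\le A_g$ be the mass taken, and let $B$ be the union of the bundles taken from all groups. Launch $B$ if it is nonempty. Then wait, if needed, until the clock has advanced by at least $d$ during the phase.

\item \emph{Commit.} If no bundle became pending, the whole draft becomes permanent. If a bundle of group $g$ became pending, pick $j\in R\cap g$ with probability $a_j/A_g$. Make the draft permanent up to and including the start of $j$, and \emph{erase} the rest. Declare $j$ long, tie it to the bundle, and wait for another $2\eta$.
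\end{enumerate}
In every phase the clock advances at least as much as the imaginary time. The final wait establishes (I2) for a newly tied job. Hence the invariant is maintained.

The launch is legal, apart from the bound $N$ that we check next. Indeed, the jobs of $R$ are released by time $t+\eta$, so by (I1) the rounded release dates of their groups have passed. If $R$ is nonempty then $\varphi\ge1$. In a light phase $a(B)\le a(R)\le\eta$. In a heavy phase the job is a group by itself and was in no earlier draft, so $B=R$.

\begin{claim}\label{clm:phases}
There are at most $N$ phases, and at most $m/\lambda$ of them produce a long job.
\end{claim}
\begin{proof}
At most $1/\lambda$ long jobs start on one machine during $[0,1)$. Consider the phases that produce no long job. At most $2/\eta$ of them are heavy, and at most $1/\eta+1$ are stopped by the time limit. In each of the others, the permanent jobs $R$ and the first job of the next phase together have mass more than $\eta$. That first job also becomes permanent. Every job is counted in this way at most twice, so there are at most $4/\eta$ such phases. The total is at most $m/\lambda+7/\eta+1\le N$.
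\end{proof}

The \emph{deficit} of a phase is $\sum_g(A_g-A'_g)$. Heavy phases have no deficit.

\begin{claim}\label{clm:deficit}
The deficits of all phases sum to at most $(m+2)\lambda^2$.
\end{claim}
\begin{proof}
Fix a group $g$. Suppose that some bundle of $g$ is never used. If $g$ is a job of mass more than $\gamma$, then it is in no draft and contributes nothing. Otherwise $g$ is one of at most $\kappa$ signature groups, and it contributes at most $2\gamma$ per phase.

Suppose instead that all bundles of $g$ are used. Then the numbers $A'_g$ sum to $a(g)$ over the phases. Each job becomes permanent at most once, so the numbers $A_g$ sum to at most $a(g)$ plus the mass erased from $g$, counted with repetitions. By Claim~\ref{clm:phases}, the total erased mass is at most $\eta m/\lambda$. The deficits therefore sum to at most $2\gamma N\kappa+\eta m/\lambda=(m+2)\lambda^2$.
\end{proof}

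We next show that the imaginary run is almost a true run, and that the game keeps up with it.

\begin{claim}\label{clm:tv}
The imaginary run is within total variation distance $O(\beta)$ of a true run of $\pi$.
\end{claim}
\begin{proof}
A true run can be generated in the same phases. Form the draft, decide independently for each job of $R$ whether it is long and what its rounded size is, and erase the draft after the first long job. Given its rounded size, the exact size of a long job has the same law in both processes. So it suffices to compare, given the past and the draft, the laws of the pair $(j,x)$ that describes the new long job, if there is one.

In a heavy phase the two laws are equal. In a light phase, the law in the true run is within $\lambda^4$ of the linear law of $R$, by Claim~\ref{clm:linear}. In the imaginary run, a pair $(j,x)$ with $j\in R\cap g$ has probability
\[
\tilde p_{j,x}=\frac{a_j}{A_g}\,p_x(B\cap g).
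\]
The ratios $p_{i,x}/a_i$ of the jobs $i\in g$ differ by at most $\xi$. Hence $|p_x(B\cap g)-A'_g\,p_{j,x}/a_j|\le\xi A'_g$, and
\[
|\tilde p_{j,x}-p_{j,x}|\le\xi a_j+\Big(1-\frac{A'_g}{A_g}\Big)p_{j,x}.
\]
Sum over $j\in R$ and $x\in G$, using $|G|\cdot a(R)\le1$ and $\sum_xp_{j,x}\le a_j/\lambda$. The distance from the linear law is at most $\xi$ plus $1/\lambda$ times the deficit of the phase.

Now couple the two runs phase by phase. By Claims~\ref{clm:phases} and~\ref{clm:deficit}, they differ with probability at most $N(\lambda^4+\xi)+(m+2)\lambda=O(\beta)$.
\end{proof}

Let $D$ be the clock minus the imaginary time at the end of the last phase. This difference never decreases from one phase to the next.

\begin{claim}\label{clm:delay}
$\E D=O(\beta)$.
\end{claim}
\begin{proof}
Initially the difference is $2\eta$. A phase increases it by at most $(\ell(B)/\varphi-d)^++L$, where the first term is $0$ if $B$ is empty, and by another $3\eta$ if the phase produces a long job. In a heavy phase $\ell(B)\le L$.

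Consider a light phase with $B$ nonempty. By the signatures and $A'_g\le A_g$ we have $\ell(B)\le\ell(R)+\xi\eta$. For $j\in R$, let $Y_j$ be its drafted size if that size is low, and $0$ otherwise. Let $\bar\ell_j=\ell_j/\Pr[X_j\le\lambda]\ge\ell_j$ be the mean of $Y_j$. The jobs of $R$ start within $[t,t+d]$ on at most $\varphi$ machines, so $\sum_{j\in R}Y_j\le\varphi(d+L)$. With $M=\sum_{j\in R}(\bar\ell_j-Y_j)$, this gives
\[
(\ell(B)/\varphi-d)^+\le L+\xi\eta+|M| .
\]
In any light phase, membership of a job in $R$ is decided before its size is drawn. Thus, given the earlier phases, $M$ is a stopped martingale, and
\[
\E M^2\le\E\sum_{j\in R}Y_j^2\le L\cdot\E\sum_{j\in R}Y_j\le Lm(\eta+L)\le L .
\]
By Claim~\ref{clm:phases}, $\E D\le2\eta+N(2L+\xi\eta+\sqrt L)+3\eta m/\lambda=O(\beta)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:lower}]
In a light phase, the signatures give
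\[
w(B\cap g)\ge w(R\cap g)-(A_g-A'_g)-\xi A'_g
\]
for every group $g$. In a heavy phase $B=R$. By Claim~\ref{clm:deficit}, after any number of phases the launched weight is therefore at least the permanently started weight minus $e=(m+2)\lambda^2+N\xi\eta=O(\beta)$.

Let $u_\pi(s)$ be the weight that has not started by time $s$ in the imaginary run. Let $u(s)$ be the weight that has not been launched by clock $s$. A job that starts by imaginary time $s$ belongs to a phase that begins by imaginary time $s$, and this phase launches its bundles by clock $s+D$. Hence $u(s+D)\le u_\pi(s)+e$, and the payment of the player is
\[
\int_0^1u(s)\,ds\ \le\ D+e+\int_0^1u_\pi(s)\,ds .
\]
The last integral is the capped cost of the imaginary run. By Claim~\ref{clm:tv} its expectation is at most $\capc(\pi)+O(\beta)$. Together with Claim~\ref{clm:delay} we get $V\le\capc(\pi)+O(\beta)$, and $\pi$ was arbitrary.
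\end{proof}

\subsection{Putting it all Together}

Given a unit instance and $\delta$, apply Lemma~\ref{lem:one} if $m=1$, and pass to the capped problem. Form the bundles and solve the game, with $\beta$ a sufficiently small constant multiple of $\delta/\Theta$. By Lemmata~\ref{lem:upper} and~\ref{lem:lower}, the resulting policy is within $\delta$ of the optimal capped cost, measured before the division of times by $\Theta$. Extend it by Lemma~\ref{lem:cap}, make it prompt, and convert it back by Lemma~\ref{lem:one} if $m=1$. Its waiting cost is at most $\wait^*+O(\delta)$. Forming the bundles takes time $f(\delta,m)\cdot\poly(|I|)$, and the size of the game does not depend on $n$. After rescaling $\delta$, Lemma~\ref{lem:bands} gives Theorem~\ref{thm:few}.

To prove Theorem~\ref{thm:add}, take $\eps\le1$ and $\theta=\eps/50$. If $m\ge9\theta^{-2}\ln(1/\theta)$, use Theorem~\ref{thm:many}. Otherwise $m$ is bounded by a function of $\eps$, and Theorem~\ref{thm:few} runs in time $f(\eps)\cdot\poly(|I|)$. By Lemma~\ref{lem:lb}, Theorem~\ref{thm:main} follows as well.

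\appendix

\section{An Instance with a Large Benchmark}\label{app:gap}

Lemma~\ref{lem:lb} needs some assumption when $m\ge2$. Take two machines and $n$ jobs with unit weights and no release dates. Each job has size $n^2$ with probability $1/n^2$, and size $0$ otherwise. All means are $1$, so $\mathsf{DET}\geq n^2/4$ and $Z\ge n^2/4$.

Now start a job whenever a machine is free. If $K$ jobs have nonzero size, then every job starts by time $n^2\lfloor K/2\rfloor\le n^2\binom K2$. The expectation of this bound is at most $n^2\binom n2/n^4\le\frac12$. Hence $\opt\le3n/2$, and $Z/\opt\ge n/6$.

\section{Missing Proofs}\label{app:missing}

\begin{proof}[Proof of Lemma~\ref{lem:one}]
In this proof a job is \emph{large} if its size exceeds $H/2$. Let $X^0_j$ have the law of $X_j$ conditioned on $X_j\le H/2$, and let $e_j=\E[X_j\one\{X_j>H/2\}]$. These are the same for the two instances. Moreover $\sum_j\E X_j^0\le1$ and $\sum_je_j\le1$, and in both instances job $j$ is large with probability at most $2e_j/H$.

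Run a prompt policy $\pi$ on the sizes $X_j^0$. Let $S_j^0$ be the start time of job $j$, and let $W_j$ be the weight of the jobs that start after it. Define
\[
\Phi(\pi)=\E\sum_j\big(w_jS^0_j+e_jW_j\big).
\]
We show that $|\wait(\pi)-\Phi(\pi)|\le6/H$ in both instances.

Generate the true sizes by first drawing all the $X^0_j$. Then, independently, declare each job large with the appropriate probability and give it a fresh large size $Y_j$. Let $\Sigma=\sum_jX^0_j$. The true run agrees with the run on $(X_j^0)$ up to the start of the first large job $J$. By promptness, every job $j$ that starts after $J$ satisfies
\[
0\le S_j^0\le1+\Sigma,\qquad\qquad Y_J\le S_j\le1+\Sigma+\sum_{i\text{ large}}Y_i .
\]
These jobs have total weight $W_J$, and every $W_i$ is at most $1$. Therefore
\[
\Big|\sum_jw_j(S_j-S_j^0)-\sum_{i\text{ large}}Y_iW_i\Big|\le(1+\Sigma)\one\{\text{some job is large}\}+\sum_{i\ne i'}Y_i\one\{i\text{ and }i'\text{ are large}\}.
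\]
By independence, the right-hand side has mean at most $4/H+2/H$, and $\sum_{i\text{ large}}Y_iW_i$ has mean $\sum_ie_i\E W_i$. This proves the bound.

To convert a policy from one instance to the other, follow it until some job is still running after time $H/2$ of processing. By then all jobs are released. When this job completes, run the remaining jobs without idle time. The new policy is prompt and has the same value of $\Phi$, so its waiting cost is larger by at most $12/H$.
\end{proof}

\begin{proof}[Proof of Claim~\ref{clm:linear}]
Let $P=\sum_{j\in R}\sum_xp_{j,x}\le\eta/\lambda=\lambda^2$. The probability that no job is long is at least $1-P$, which is the probability of ``none''. The probability that $j$ is the only long job and has rounded size $x$ lies between $(1-P)p_{j,x}$ and $p_{j,x}$. A maximal coupling thus succeeds with probability at least $(1-P)+(1-P)P=1-P^2\ge1-\lambda^4$.
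\end{proof}

\end{document}
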